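\documentclass[11pt,a4paper]{article}
\usepackage{jheppub}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\def\CL{{\cal L}}
\def\CM{{\cal M}}
\def\CT{{\cal T}}

\title{BPS Vortices with Nonzero Stress Tensor as Absolute Energy Minima in Generalized Born-Infeld-Higgs Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{First-order equations for vortices with nonzero stress tensor in the generalized Born-Infeld-Higgs model were derived by Atmaja with the BPS Lagrangian method, but no regular solution was found. In this article we show that the branch studied there always has infinite energy, and that the same equations have regular finite energy solutions once their constraint equation is not split in powers of the radial coordinate. We turn the BPS Lagrangian into a lower bound on the energy of arbitrary static fields, without any symmetry assumption. Under an explicit condition of type I on the couplings we prove, for every winding number $n\neq0$, that this bound is attained, and only by rotationally symmetric vortices. Their radial pressure is positive everywhere, and their energy per flux quantum decreases strictly with $|n|$. The result covers the standard Maxwell-Higgs model at every coupling below the critical one. There it proves, for all $n$, the conjecture of Jaffe and Taubes that the symmetric $n$-vortex is the global minimum of the energy.}

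\begin{document}
\maketitle
\flushbottom

\section{Introduction}

Magnetic vortices are the finite energy solitons of planar gauge theories with a broken $U(1)$ symmetry. They describe flux lines in superconductors~\cite{Abrikosov} and the cross sections of relativistic strings~\cite{NO}. For a specially tuned potential, the energy is a topological term plus a sum of squares~\cite{Bogomolny}. Setting the squares to zero gives the first-order Bogomolnyi-Prasad-Sommerfield (BPS) equations, whose solutions have the least energy among all fields of the same winding number.

Tuned potentials are known for the Born-Infeld-Higgs model~\cite{SH} and for its generalization with field dependent couplings~\cite{Casana}, where existence of the vortices has also been proved~\cite{Shao}. These vortices have vanishing stress tensor, as supersymmetric BPS states do~\cite{MS}. First-order equations with nonzero stress, labelled by a constant $C_0\neq0$, were obtained for the generalized Maxwell-Higgs model in~\cite{ARH}. Atmaja~\cite{Atmaja} rederived them with the BPS Lagrangian method of~\cite{Method} and extended them to the generalized Born-Infeld-Higgs model. The expansions examined there did not meet the boundary conditions, and gravity or additional dimensions were proposed as remedies. It remained open whether the equations have regular solutions, and whether such solutions saturate an energy bound.

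The second question is an old one even in the standard Maxwell-Higgs model. Normalize its quartic coupling so that $\lambda=1$ is critical. Rotationally symmetric vortices exist for all $\lambda$ and $n$~\cite{BC}, and Murakami recently showed that their profile is unique~\cite{Mu1}. Gustafson and Sigal~\cite{GS} proved that they are linearly stable if $|n|=1$ or $\lambda<1$, and unstable if $|n|\geq2$ and $\lambda>1$. Jaffe and Taubes~\cite{JT} conjectured that the stable ones are global minima; see~\cite{CJ} for a precise formulation. For $|n|=1$ this was proved by Rivi\`ere at large $\lambda$~\cite{Riviere}, and very recently by Murakami for all $\lambda$~\cite{Mu2}. The last work is the closest to ours: it bounds the energy in terms of $|\phi|$ and then rearranges $|\phi|$, as we also do. We know of no earlier proof for $|n|\geq2$ and $\lambda<1$, or for Born-Infeld vortices with nonzero stress.

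In this article we answer both questions for a class of generalized Born-Infeld-Higgs models which contains the whole range $0<\lambda<1$ of the standard model. For every $n\neq0$ we show that the energy has an absolute minimum, that every minimum is rotationally symmetric, and that it solves the BPS equations of~\cite{Atmaja} with strictly positive radial pressure. The main observation is that the term $X_2f'^2$ added to the BPS Lagrangian in~\cite{Atmaja} is, for $X_2>0$, a Dirichlet energy which is smallest when the level sets of $|\phi|$ are concentric circles.

In section~\ref{sec2} we recall the method, explain why the branch $C_0\neq0$ fails, and derive the energy bound. In section~\ref{sec3} we prove that the bound is attained and find all fields that attain it. Section~\ref{sec4} treats the stress tensor and the binding energy. Section~\ref{sec5} specializes to the quartic potential, and section~\ref{sec6} collects the results.

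\section{BPS Lagrangian Method}
\label{sec2}

The generalized Born-Infeld-Higgs model is~\cite{Casana}
\begin{equation}
 \CL=-b^2\left(\sqrt{1+\frac{G(\rho)}{2b^2}F_{\mu\nu}F^{\mu\nu}}-1\right)+w(\rho)|D_\mu\phi|^2-V(\rho),\qquad \rho=|\phi|,
\end{equation}
with $D_\mu=\partial_\mu+iA_\mu$, $G,w>0$ and $V\geq0$. Static fields with $A_t=0$ and magnetic field $B=-F_{12}$ have energy
\begin{equation}
\label{energy}
 E=\int d^2x\left[U(B,\rho)+w|D_i\phi|^2+V\right],\qquad U=b^2\left(\sqrt{1+GB^2/b^2}-1\right).
\end{equation}
For $|H|<b\sqrt G$ we introduce the Legendre transform of $U$ and its derivative,
\begin{equation}
 S(H,\rho)=b^2\left(1-\sqrt{1-\frac{H^2}{b^2G}}\right),\qquad
 \beta(H,\rho)=\partial_HS=\frac{H}{G\sqrt{1-H^2/(b^2G)}}.
\end{equation}
Then
\begin{equation}
\label{young}
 U(B,\rho)+S(H,\rho)-HB\geq0,
\end{equation}
with equality only at $B=\beta(H,\rho)$. At that point $\partial_\rho U=-\partial_\rho S=G'H\beta/(2G)$. A prime always denotes the derivative of a function with respect to its own argument. The generalized Maxwell-Higgs model is included throughout as $b=\infty$, with $U=GB^2/2$ and $S=H^2/(2G)$.

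Charge conjugation lets us take $n\geq1$. The symmetric ansatz and its boundary conditions are
\begin{equation}
\label{ansatz}
 \phi=f(r)e^{in\theta},\quad A_\theta=a(r)-n,\qquad (f,a)(0)=(0,n),\quad (f,a)(\infty)=(1,0),
\end{equation}
so that $B=-a'/r$. In our notation the BPS Lagrangian of~\cite{Atmaja} is
\begin{equation}
\label{LBPS}
 \CL_{BPS}=\frac1r\frac{d}{dr}\big(aH(f)\big)-X_0(f)-X_2(f)f'^2,
\end{equation}
where
\begin{equation}
\label{X}
 X_0=V-S(H(f),f),\qquad X_2=w-\frac{H'(f)^2}{4wf^2}.
\end{equation}
It leads to the BPS equations
\begin{equation}
\label{BPS}
 f'=\frac{af}{r}\sqrt{\frac{w}{w-X_2}},\qquad -\frac{a'}{r}=\beta(H(f),f).
\end{equation}
They are supplemented by a constraint, the Euler-Lagrange equation of (\ref{LBPS}),
\begin{equation}
\label{constraint}
 2X_2\,(rf')'+rX_2'(f)f'^2=rX_0'(f).
\end{equation}

\subsection{The branch $C_0\neq0$}

Inserting (\ref{BPS}) into (\ref{constraint}) produces one term proportional to $a^2/r$ and one proportional to $r$. In~\cite{Atmaja} they were set to zero separately, which gives $X_2=wC_0/(wf^2+C_0)$. The first BPS equation then reads $w(f'^2-a^2f^2/r^2)=C_0a^2/r^2$, and hence
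\begin{equation}
 w\left(f'^2+\frac{a^2f^2}{r^2}\right)\geq|C_0|\frac{a^2}{r^2}.
\end{equation}
Since $a(0)=n\neq0$, the energy diverges at the origin. \emph{The branch $C_0\neq0$ contains no finite energy vortex}, even if $G$, $w$ and $V$ are allowed to be singular.

The splitting is sufficient for (\ref{constraint}) but it is not necessary, because along a single solution $r$ and $a$ are themselves functions of $f$. We therefore keep (\ref{constraint}) whole, and let a variational principle choose $H$.

\subsection{BPS Lagrangian without rotational symmetry}

From now on we impose two conditions.
\begin{description}
 \item[(C1)] $G$, $w$ and $V$ are smooth functions of $\rho^2$, $V(1)=0$, and $V\geq c(1-\rho)^2$ on $[0,1]$ for some $c>0$.
 \item[(C2)] $K(\rho)\equiv\int_\rho^1 2w(t)\,t\,dt<b\sqrt{G(\rho)}$ on $[0,1]$.
\end{description}
Let $\CT$ be the set of Borel functions $\tau:(0,1)\to[0,1]$. We parametrize (\ref{X}) by
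\begin{equation}
 H_\tau(\rho)=\int_\rho^1 2w(t)\,t\,\tau(t)\,dt,\qquad X_0=V-S(H_\tau,\rho),\qquad X_2=w(1-\tau^2)\geq0,
\end{equation}
and set $\tau=H_\tau=0$ for $\rho\geq1$. On $[0,1]$ we have $0\leq H_\tau\leq K$. Hence, uniformly in $\tau$, the functions $H_\tau$ and $\beta(H_\tau,\rho)$ are $O(1-\rho)$, while $S(H_\tau,\rho)$ and $X_0$ are $O((1-\rho)^2)$. We write $x_\pm=\max(\pm x,0)$.

By a configuration we mean any pair with $\phi\in W^{1,2}_{loc}(\mathbb R^2)$, $A\in L^2_{loc}$, $B\in L^1_{loc}$ and $E<\infty$. Put $v_i={\rm Im}(\bar\phi D_i\phi)/\rho^2$ where $\rho>0$, and $v=0$ elsewhere. Then $|D_i\phi|^2=|\nabla\rho|^2+\rho^2|v|^2$ almost everywhere. Finite energy gives $(1-\rho)_+\in W^{1,2}(\mathbb R^2)$, and on the set $\{\rho<1\}$ it gives $\rho v\in L^2$ and $B\in L^1+L^2$. So the density
\begin{equation}
 \Omega_\tau=H_\tau(\rho)B+2w(\rho)\tau(\rho)\,\rho\,\nabla\rho\times v
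\end{equation}
is integrable for every bounded Borel function $\tau$ on $(0,1)$, and it is linear in $\tau$.

This density is topological. Let $\chi$ be smooth, zero near $0$ and constant for large argument. Then
\begin{equation}
\label{curl}
 {\rm curl}\big(\chi(\rho)v\big)=\chi'(\rho)\nabla\rho\times v-\chi(\rho)B.
\end{equation}
This is immediate for smooth fields, and it holds for configurations in the sense of distributions by mollifying $\phi$ and $A$. If $\tau\in C_c^\infty(0,1)$ and $H_\tau(0)=0$, the choice $\chi=-H_\tau$ exhibits $\Omega_\tau$ as the curl of an integrable field, so its integral vanishes. By linearity there is a number $n$, independent of $\tau\in C^\infty_c(0,1)$, such that
\begin{equation}
\label{top}
 \int d^2x\,\Omega_\tau=2\pi nH_\tau(0).
\end{equation}
Both sides are continuous under bounded pointwise limits, so (\ref{top}) holds for all bounded Borel $\tau$.

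The number $n$ is the winding number. For smooth fields with $\rho\to1$ this follows from (\ref{curl}) with $\chi=H_\tau(0)-H_\tau$, because the circulation of $v$ around a large disc is $2\pi$ times the winding number minus the enclosed flux. In general, (\ref{top}) with $\tau=1/w$ is the vorticity integral of $\phi/\max(1,\rho)$, which is the usual definition of the winding number~\cite{CJ,Mu2}.

We now define the energy associated with the BPS Lagrangian,
\begin{equation}
 I_\tau[\rho]=2\pi nH_\tau(0)+\int_{\rho<1}d^2x\left[X_2(\rho)|\nabla\rho|^2+X_0(\rho)\right].
\end{equation}
Let $\nabla^\perp=(-\partial_2,\partial_1)$, and let $E_{\rho\geq1}\geq0$ be the energy contained in $\{\rho\geq1\}$. Expanding the square below and using (\ref{top}) gives the identity
\begin{equation}
\label{identity}
 E=I_\tau[\rho]+\int_{\rho<1}d^2x\left[w\left|\rho v-\tau\nabla^\perp\rho\right|^2+\big(U+S-H_\tau B\big)\right]+E_{\rho\geq1}.
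\end{equation}
By (\ref{young}), $E\geq I_\tau[\rho]$ for every $\tau\in\CT$. The integrand in (\ref{identity}) vanishes exactly when
\begin{equation}
\label{BPS2d}
 \rho v=\tau(\rho)\nabla^\perp\rho,\qquad B=\beta(H_\tau(\rho),\rho).
\end{equation}
On the ansatz (\ref{ansatz}), and for $\tau>0$, these are the BPS equations (\ref{BPS}).

As an example take $b=\infty$, $G=w=1$ and $V=\frac\lambda2(1-\rho^2)^2$ with $\lambda\leq1$. The constant $\tau=\sqrt\lambda$ gives $X_0=0$ and $X_2=1-\lambda$, hence the familiar bound $E\geq2\pi n\sqrt\lambda$. Partial completions of the square with constant weights are well known, see e.g.~\cite{CLP}. This one is never saturated for $\lambda<1$, so we will need $\tau$ to depend on $\rho$.

\subsection{Reduction to monotone profiles}

We use one classical result. Let $0\leq\psi\in W^{1,2}(\mathbb R^2)$, and let $\psi^\#$ be its symmetric decreasing rearrangement. The P\'olya-Szeg\H{o} inequality states that $\int|\nabla\psi|^2\geq\int|\nabla\psi^\#|^2$. The Brothers-Ziemer theorem states that if equality holds, and $\nabla\psi^\#\neq0$ almost everywhere on $\{0<\psi^\#<\sup\psi^\#\}$, then $\psi$ is a translate of $\psi^\#$~\cite{BZ,BF}.

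Let $\CM$ be the set of nondecreasing radial functions $0\leq f\leq1$ with $1-f\in W^{1,2}(\mathbb R^2)$. They are absolutely continuous and tend to $1$ at infinity. We write $f_0=\lim_{r\to0}f(r)$, and we do not require $f_0=0$.

Given $\rho$, define $\rho^*\in\CM$ by $1-\rho^*=((1-\rho)_+)^\#$. Replacing $\rho$ by $\rho^*$ does not change the integral of $X_0$. The gradient term of $I_\tau$ equals $\int|\nabla\Gamma(\rho)|^2$, where
\begin{equation}
\label{Gamma}
 \Gamma(\rho)=\int_{\min(\rho,1)}^1\sqrt{X_2(t)}\,dt,\qquad \Gamma(\rho)^\#=\Gamma(\rho^*).
\end{equation}
Therefore $I_\tau[\rho]\geq I_\tau[\rho^*]$. We conclude that \emph{every configuration of winding number $n$ obeys}
\begin{equation}
\label{bound}
 E\geq I[\rho^*]\geq E_n,\qquad\text{where}\quad I[f]=\sup_{\tau\in\CT}I_\tau[f],\quad E_n=\inf_{f\in\CM}I[f].
\end{equation}

\section{Generalized Born-Infeld-Higgs Model}
\label{sec3}

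To saturate (\ref{bound}) we need a condition which makes the vortices attract. Define
\begin{equation}
 \Sigma(H,\rho)=V'(\rho)+\beta(H,\rho)\left(2w\rho+\frac{G'H}{2G}\right).
\end{equation}
\begin{description}
 \item[(C3)] $\partial_H\Sigma>0$ for $0<\rho\leq1$ and $0\leq H\leq K(\rho)$. Moreover there is a continuous $\tau_0\in\CT$, not identically $1$, such that $\Sigma(H_{\tau_0}(\rho),\rho)=0$ on $[0,1]$.
\end{description}
The first requirement is automatic if $G'\geq0$ on $[0,1]$. With $H_0\equiv H_{\tau_0}$, the second says that
\begin{equation}
\label{family}
 V(\rho)=\int_\rho^1\beta(H_0(t),t)\left(2wt+\frac{G'H_0}{2G}\right)dt,\qquad 0\leq\rho\leq1.
\end{equation}
The excluded case $\tau_0\equiv1$ is the tuned potential $V=S(K,\rho)$ of the stressless vortices. For any smooth $G$ and $w$ with $G'\geq0$ and (C2), every $\tau_0\not\equiv1$ which is smooth in $\rho^2$ and satisfies $0<\tau_0\leq1$ on $[0,1]$ gives an admissible potential through (\ref{family}). So the potential still contains an arbitrary function.

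Since $\frac{d}{d\rho}[V-S(K(\rho),\rho)]=\Sigma(K(\rho),\rho)$ and $K\geq H_0$, condition (C3) implies
\begin{equation}
\label{below}
 V-S(K(\rho),\rho)=-\int_\rho^1\Sigma(K(t),t)\,dt\leq0.
\end{equation}
The inequality is strict near $\rho=0$, because $K(0)>H_0(0)$.

\subsection{The optimal BPS Lagrangian}
\label{optimal}

We first find an upper bound for $I$. For real $p$ and $q$ let
\begin{equation}
 k(p,q)=\max_{0\leq\tau\leq1}\left[(1-\tau^2)p^2+2\tau pq\right]=k(-p,-q).
\end{equation}
If $pq\leq0$ then $k=p^2$. If $p,q\geq0$ then $k=2pq+(p-q)_+^2$, and the maximum is reached when $\tau p=\min(p,q)$.

Let $a(r)=n-\int_0^rB(s)s\,ds$, with $B\geq0$ bounded and $a\geq0$. Let $g$ be an element of $\CM$ plus a radial Lipschitz function of bounded support. Regarding the couplings as even functions, we put
\begin{equation}
 R[g,a]=2\pi n\int_0^{|g(0)|}2wt\,dt+\int d^2x\left[U(B,g)+V(g)+w(g)\,k\!\left(g',\frac{ag}{r}\right)\right].
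\end{equation}
For $\rho=|g|$ and any $\tau\in\CT$, the definition of $k$ and (\ref{young}) show that the integrand is at least
\begin{equation}
 X_2\rho'^2+X_0-\frac1r\frac{d}{dr}\big(aH_\tau(\rho)\big).
\end{equation}
The last term integrates to $2\pi nH_\tau(\rho(0))$, and $H_\tau(0)-H_\tau(\rho(0))\leq\int_0^{\rho(0)}2wt\,dt$. Hence $R[g,a]\geq I_\tau[\rho]\geq I_\tau[\rho^*]$ for all $\tau$, and so
\begin{equation}
\label{Rbound}
 R[g,a]\geq E_n.
\end{equation}
For $f\in\CM$ the same computation gives $R[f,a]=I_\tau[f]$ whenever, almost everywhere,
\begin{equation}
\label{opt}
 B=\beta(H_\tau(f),f),\qquad \tau(f)f'=\min\left(f',\frac{af}{r}\right),\qquad \tau=1\ \text{on }(0,f_0).
\end{equation}

Next we show that (\ref{opt}) can be solved for every $f\in\CM$. As a function of $\tau\in\CT\subset L^2(0,1)$, $I_\tau[f]$ is concave, because $S$ is convex in $H$. It is continuous by dominated convergence, since $f'=0$ almost everywhere on the preimage of a null set. It therefore attains its maximum on the weakly compact set $\CT$.

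Take a maximizer $\tau$, and define $B$, and then $a$, by the first equation in (\ref{opt}). As $B(1-f)$ is integrable, Fubini's theorem gives
\begin{equation}
 \int d^2x\,B\,\delta H_\tau(f)=2\pi\int_0^\infty 2wf\,\delta\tau(f)f'\,(n-a)\,dr.
\end{equation}
The first variation is thus
\begin{equation}
 \delta I_\tau[f]=2\pi n\int_0^{f_0}2wt\,\delta\tau\,dt+\int d^2x\;2w\,\delta\tau(f)\,f'\left(\frac{af}{r}-\tau(f)f'\right).
\end{equation}
It is nonpositive whenever $\tau+\delta\tau\in\CT$. Since $f$ is injective on $\{f'>0\}$, it follows that $\tau=1$ on $(0,f_0)$, and that $\tau(f)f'$ is the point of $[0,f']$ nearest to $af/r$.

It remains to check that $a\geq0$. The function $a$ is nonincreasing. If $a(r_1)=0$, then $\tau(f)f'=0$ for $r>r_1$. There $H_\tau(f)$ is constant, hence zero, so $B=0$ and $a=0$. This proves $a\geq0$, and with it (\ref{opt}). Thus \emph{every $f\in\CM$ has a maximizing $\tau$, and every such $\tau$ satisfies (\ref{opt}) and $I[f]=I_\tau[f]=R[f,a]$.}

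\subsection{Existence of a minimizing profile}

Let $f_j\in\CM$ with $I[f_j]\to E_n$. Taking $\tau=0$ and using (C1), we see that $1-f_j$ is bounded in $W^{1,2}$. By monotonicity $1-f_j(r)\leq C/r$. A subsequence converges weakly, and pointwise for $r>0$, to some $f\in\CM$.

Suppose first that $\tau$ vanishes near $1$. Then the functions $S(H_\tau(f_j),f_j)$ are uniformly bounded and supported in a fixed disc, so their integrals converge. The terms $\int V(f_j)$ and $\int|\nabla\Gamma(f_j)|^2$ are lower semicontinuous. Hence $I_\tau[f]\leq E_n$. Cutting off a general $\tau$ near $1$ and using continuity in $\tau$, we obtain $I[f]=E_n$.

We also need a strict upper bound. Take $g=\min(1,(r/\epsilon)^{n/2})$, $\tau\equiv1$ and $B=\beta(K(g),g)$. The total flux is $O(\epsilon^2)$, so $a\geq n/2$ for small $\epsilon$. Then $g'\leq ag/r$, and (\ref{opt}) holds. From (\ref{Rbound}) and (\ref{below}),
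\begin{equation}
\label{strict}
 E_n\leq2\pi nK(0)+\int d^2x\left[V(g)-S(K(g),g)\right]<2\pi nK(0).
\end{equation}

\subsection{Euler-Lagrange equations}

Let $f$ be any minimizer of $I$, with $\tau$ and $a$ as in section~\ref{optimal}. At this stage $f$ could have flat pieces, $f_0$ could be positive, and $R[f,a]$ could be smaller than the true energy of $(f,a)$. We will exclude all three possibilities. Write
\begin{equation}
 h(r)=H_\tau(f(r)),\qquad \mu(r)=\min(rf',af)\geq0.
\end{equation}
By (\ref{opt}),
\begin{equation}
\label{ah}
 a'=-r\beta(h,f),\qquad h'=-\frac{2wf\mu}{r}.
\end{equation}

By (\ref{Rbound}), $f$ minimizes $R[\,\cdot\,,a]$ also among profiles that are not monotone. We take $g=f+\epsilon\xi$ with $\xi(r)=-\int_r^\infty\zeta$, where $\zeta$ is bounded with compact support in $(0,\infty)$, and let $\epsilon\downarrow0$.

For $p>0$ and $q\geq0$ we have $\partial_pk=2\max(p,q)$ and $\partial_qk=2\min(p,q)$. At $p=0$ the one-sided variation of $k$ is $2q(\delta p)_+$. We may differentiate under the integral. Indeed, away from the origin $k$ has Lipschitz constant $O(|p|+|q|)$. Near the origin $\xi'=0$, and we use $k\leq p^2+2|pq|$, $|\partial_qk|\leq2|p|$ and $\int f'dr\leq1$.

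Define an absolutely continuous function $P$ by
\begin{equation}
\label{P}
 2w(f)P=2nw(f_0)f_0+\int_0^r\Lambda,\qquad \Lambda=r\left(V'+\partial_\rho U+w'k\right)+\frac{2wa\mu}{r}.
\end{equation}
The terms $2nw(f_0)f_0\,\xi(0)+\int\Lambda\xi\,dr$ in the variation of $R/2\pi$ add up to $-\int2wP\zeta\,dr$. Minimality therefore gives
\begin{equation}
 \int_{f'>0}2w\big(\max(rf',af)-P\big)\zeta\,dr+\int_{f'=0}2w\big(af\zeta_+-P\zeta\big)dr\geq0.
\end{equation}
Since $\zeta$ is arbitrary, almost everywhere
\begin{equation}
\label{Pcases}
 P=\max(rf',af)\ \ \text{if }f'>0,\qquad 0\leq P\leq af\ \ \text{if }f'=0.
\end{equation}
In particular $0\leq rf'\leq P$, so $f'$ is locally bounded for $r>0$.

It follows that $f>0$ for $r>0$. Indeed $V'$, $G'$ and $w'$ are $O(f)$, so $|\Lambda|\leq Cf$ on compact subsets of $(0,\infty)$. If $f(r_1)=0$ with $r_1>0$, then $f=P=0$ on $[0,r_1]$. Gronwall's inequality for $f+2wP$ would give $f\equiv0$, which is not in $\CM$.

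\subsection{Positivity of $X_2$}

We now prove that $rf'>af$. For solutions of the standard radial equations with $\lambda<1$, this inequality is due to Gustafson and Sigal~\cite{GS}. Here we need it before knowing that $(f,a)$ solves the field equations. Put
\begin{equation}
 u=P-af,\qquad Y=h-H_0(f).
\end{equation}
Then $u(0)=0$ and $Y(\infty)=0$. From (\ref{Pcases}) we have, almost everywhere,
\begin{equation}
 rf'=\mu+u_+,\qquad f'P=f'(af+u_+),\qquad rk=2aff'+u_+^2/r.
\end{equation}
Differentiating $u$ and $Y$ with the help of (\ref{ah}) and (\ref{P}), we find
\begin{align}
 u'&=\frac{r}{2w}\Sigma(h,f)-\frac1r\left(a+\frac{w'}{2w}(P+af)\right)u_+,\label{ueq}\\
 Y'&=\frac{2wf}{r}\Big(\tau_0(f)\,u_+-\big(1-\tau_0(f)\big)\mu\Big).\label{Yeq}
\end{align}
By (C3), the first term in (\ref{ueq}) is $d(r)Y$, with $d$ continuous and positive for $r>0$. So on every compact subinterval of $(0,\infty)$ there is a constant $C$ such that
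\begin{equation}
 (u_++Y_+)'\leq C(u_++Y_+),\qquad (u_++Y_-)'\geq-C(u_++Y_-).
\end{equation}
Gronwall's inequality has two consequences for any $r_0>0$.
\begin{enumerate}
 \item If $u(r_0)\leq0$ and $Y(r_0)\leq0$, then $u\leq0$ for all $r\geq r_0$. By (\ref{Yeq}), $Y$ is nonincreasing there. Since $Y(\infty)=0$, we get $Y=0$ on $[r_0,\infty)$.
 \item If $u(r_0)\leq0$ and $Y(r_0)\geq0$, then $u\leq0\leq Y$ on $(0,r_0]$. By (\ref{ueq}), $u'=dY\geq0$ there. Since $u(0)=0$, we get $u=Y=0$ on $(0,r_0]$.
\end{enumerate}

Suppose that $u(r_0)\leq0$ for some $r_0>0$. One of the two cases applies and gives $Y(r_0)=0$, so both apply. Then $u\leq0$ and $Y=0$ everywhere. The first fact gives $\mu=rf'$, and so $h=K(f)$ by (\ref{ah}). The second then gives $H_0=K$ on $[f_0,1]$. By (\ref{below}), $V=S(K,\rho)$ on this interval. The choice $\tau\equiv1$ now yields $E_n=I[f]\geq2\pi nK(0)$, which contradicts (\ref{strict}).

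Hence $u>0$ for all $r>0$. By (\ref{Pcases}), \emph{every minimizer of $I$ satisfies}
\begin{equation}
\label{key}
 rf'=P>af\qquad\text{for all }r>0.
\end{equation}

\subsection{Near origin and near boundary behaviour}

By (\ref{key}) we have $\mu=af$ and $k=f'^2+a^2f^2/r^2$. Equations (\ref{ah}) and (\ref{P}) become
\begin{equation}
\label{EL}
\begin{split}
 (2rwf')'&=r\left[V'+\partial_\rho U+w'\left(f'^2+\frac{a^2f^2}{r^2}\right)\right]+\frac{2wa^2f}{r},\\
 h'&=-\frac{2wf^2a}{r},\qquad a'=-r\beta(h,f).
\end{split}
\end{equation}
These are the field equations of the model on the ansatz (\ref{ansatz}). In particular $f$ and $a$ are smooth for $r>0$, with $f'>0$ and $0<f<1$.

As $r\to0$ we have $rf'=P\to nf_0$. Since $f$ is bounded, $f_0=0$. Thus $R[f,a]=E_n$ is the true energy of the symmetric field. Its finiteness gives $\int^\infty a^2dr/r<\infty$, so $a(\infty)=0$.

If $a$ vanished at a finite radius, $h$ would vanish there too, as we saw in section~\ref{optimal}. Uniqueness for the second line of (\ref{EL}) would then give $a\equiv0$. So $a$, $h$ and $B$ are positive everywhere. Also $B$ is bounded, by (C2).

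Near the origin the coefficient of $u_+$ in (\ref{ueq}) is negative, and $|\Sigma|\leq Cf$. Hence $u'\leq Crf$, and $0<u\leq Cr^2f$ because $f$ increases. This gives $f'/f=n/r+O(r)$, that is
\begin{equation}
\label{origin}
 f=c_nr^n\big(1+O(r^2)\big),\quad c_n>0,\qquad a=n-O(r^2).
\end{equation}
So $\phi$ and $A$ are Lipschitz at the origin.

Finally, (\ref{opt}) gives $\tau(f)=af/(rf')\in(0,1)$. Therefore \emph{$(f,a)$ is a regular vortex of energy $E_n$ which solves the BPS equations (\ref{BPS}) with $0<X_2<w$.} By (\ref{bound}) it is an absolute minimum of the energy at winding number $n$.

\subsection{Saturation of the bound}

Let $(\phi,A)$ be any configuration with winding number $n$ and $E=E_n$. By (\ref{bound}), $f=\rho^*$ minimizes $I$, so it has all the properties found above. With its maximizing $\tau$,
\begin{equation}
 E_n=E\geq I_\tau[\rho]\geq I_\tau[f]=E_n.
\end{equation}
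So the P\'olya-Szeg\H{o} inequality is an equality for $\Gamma(\rho)$. Because $X_2>0$ and $f'>0$, the function $\Gamma$ is strictly decreasing on $[0,1]$, and $\nabla\Gamma(f)\neq0$ for $r>0$. The Brothers-Ziemer theorem gives $\rho=f(r)$ after a translation.

Equality in (\ref{identity}) now gives (\ref{BPS2d}), that is $v=a\nabla\theta$ and $B=-a'/r$. The second relation says that $(a-n)\nabla\theta-A$ is curl free on the plane, hence equal to $\nabla\alpha$ for some $\alpha\in W^{1,2}_{loc}$. The first then says that the unimodular function $\phi\,e^{-in\theta-i\alpha}/f$ has zero gradient for $r>0$, so it is constant. Thus \emph{every absolute minimum is, up to a translation and a gauge transformation, one of the symmetric vortices constructed above.}

\section{Energy-Momentum Tensor}
\label{sec4}

On the ansatz (\ref{ansatz}) the stress tensor is diagonal~\cite{Atmaja}. Its magnetic part is $hB-U=S(h,f)$, so
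\begin{equation}
 T_{rr}=\sigma-X_0,\qquad \frac{T_{\theta\theta}}{r^2}=-\sigma-X_0,\qquad \sigma=w\left(f'^2-\frac{a^2f^2}{r^2}\right)=X_2f'^2>0.
\end{equation}
Multiplying the first equation in (\ref{EL}) by $rf'$ and using the other two, we obtain
\begin{equation}
\label{cons}
 (r^2\sigma)'=r^2\left[(V'+\partial_\rho U)f'-Bh'\right]=r^2\frac{d}{dr}X_0(f).
\end{equation}
Dividing by $rf'$ gives the constraint (\ref{constraint}), which our vortices therefore satisfy. Equation (\ref{cons}) is also the conservation law $T_{rr}'=-2\sigma/r$. So $T_{rr}$ is strictly decreasing. It is integrable over the plane, and hence
\begin{equation}
\label{pressure}
 T_{rr}(r)=2\int_r^\infty X_2f'^2\,\frac{ds}{s}>0,\qquad \lim_{r\to\infty}r^2T_{rr}=0.
\end{equation}

Near the origin $\sigma=wu(P+af)/r^2\to0$, so the two pressures have the same finite positive limit there. The angular pressure is $T_{\theta\theta}/r^2=(rT_{rr})'$. Its integral over $r$ vanishes, so it changes sign.

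Likewise $(r^2T_{rr})'=-2rX_0$ gives $\int rX_0\,dr=0$. This is the virial condition imposed in~\cite{ARH,Atmaja}, which here holds automatically. The energy $E_n=I_\tau[f]$ can then be written as a boundary term plus the total radial pressure,
\begin{equation}
\label{mass}
 E_n=2\pi nH_\tau(0)+\int d^2x\,T_{rr}.
\end{equation}

\subsection{Binding energy}

Let $N>n$ and $\kappa=N/n$. We display the winding number as a superscript on $I$. Let $f$ minimize $I^{(n)}$, put $\tilde f(r)=f(r/\sqrt\kappa)$, and let $\tau$ maximize $I^{(N)}_\tau[\tilde f]$. The gradient term is scale invariant, so
\begin{equation}
 E_N\leq I_\tau^{(N)}[\tilde f]=\kappa I^{(n)}_\tau[f]-(\kappa-1)\int d^2x\,X_2f'^2\leq\kappa E_n.
\end{equation}
If $E_N=\kappa E_n$, then $\tilde f$ would be a minimizer with $X_2=0$, which section~\ref{sec3} excludes.

In the other direction, let $f$ minimize $I^{(N)}$ and let $\tau$ maximize $I_\tau^{(n)}[f]$. Then
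\begin{equation}
 E_N\geq I^{(n)}[f]+2\pi(N-n)H_\tau(0)\geq E_n.
\end{equation}
If $E_N=E_n$, then $f$ would minimize $I^{(n)}$ with $\tau=0$, which is also excluded. Hence
\begin{equation}
\label{binding}
 E_n<E_N<\frac Nn\,E_n\qquad\text{for }N>n\geq1.
\end{equation}
In particular $E_{n+m}<E_n+E_m$ for $n,m\geq1$, so separating a vortex into distant clusters always costs energy.

\section{Standard Maxwell-Higgs and Born-Infeld-Higgs Models}
\label{sec5}

Take $G=w=1$ and $V=\frac\lambda2(1-\rho^2)^2$ with $\lambda>0$. Then (C1) holds and $K=1-\rho^2$, so (C2) means $b>1$. We have $\Sigma=2\rho\left(\beta-\lambda(1-\rho^2)\right)$, which increases with $H$ and vanishes at
\begin{equation}
 H_0=\frac{\lambda(1-\rho^2)}{\sqrt{1+\lambda^2(1-\rho^2)^2/b^2}},\qquad\text{so that}\qquad
 \tau_0=\frac{\lambda}{\left(1+\lambda^2(1-\rho^2)^2/b^2\right)^{3/2}}.
\end{equation}

For $1<b<\infty$, condition (C3) therefore holds for all $0<\lambda\leq1$. Thus the Born-Infeld term binds vortices even at $\lambda=1$, where the Maxwell vortices do not interact. This agrees with the numerical results of~\cite{BM}. That work also finds a critical value of $b$ at which the regular solutions end, so some restriction like (C2) is to be expected.

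For $b=\infty$ we have $\tau_0=\lambda$, and (C3) holds for all $0<\lambda<1$. Up to rescalings of length and energy, this is the model of~\cite{Mu1,Mu2} with the same $\lambda$. By~\cite[Theorem A]{Mu1}, its radial equations have exactly one solution with the boundary values (\ref{ansatz}). We conclude that \emph{for every $0<\lambda<1$ and every $n\neq0$, the Nielsen-Olesen $n$-vortex is the unique minimum of the energy among all finite energy configurations of winding number $n$, up to translations and gauge transformations.}

For $|n|\geq2$ this range of $\lambda$ is optimal. At $\lambda=1$ the zeros of a minimum can be placed anywhere~\cite{JT}, and for $\lambda>1$ the symmetric vortex is unstable~\cite{GS}. Combined with~\cite{JT,Mu2}, our result shows that the symmetric vortex is a global minimum whenever it is linearly stable.

\section{Conclusions and Remarks}
\label{sec6}

We have shown that the branch $C_0\neq0$ of~\cite{ARH,Atmaja} never has finite energy, and that this is caused by splitting the constraint equation. Without the splitting, neither gravity nor additional dimensions are needed. For every generalized Born-Infeld-Higgs or Maxwell-Higgs model satisfying (C1)--(C3), and every $n\geq1$, we proved the following.
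\begin{enumerate}
 \item Every static configuration with $A_t=0$ and winding number $n$ satisfies
 \begin{equation}
  E\geq E_n=\min_{f\in\CM}\,\max_{\tau\in\CT}\left\{2\pi nH_\tau(0)+\int d^2x\left[X_2f'^2+X_0\right]\right\},
 \end{equation}
 and the bound is attained.
 \item Every configuration that attains it is, up to a translation and a gauge transformation, a regular vortex of the form (\ref{ansatz}). It solves the field equations, the BPS equations (\ref{BPS}) with $0<X_2<w$, and the constraint (\ref{constraint}).
 \item Its radial pressure is positive and strictly decreasing, and its angular pressure changes sign. Its energy satisfies (\ref{mass}) and (\ref{binding}).
\end{enumerate}
For the standard Maxwell-Higgs model this is the type I part of the Jaffe-Taubes conjecture. Existence of the minimum and monotonicity of $E_n$ are also the hypotheses on $\lambda$ and $n$ under which Czubak and Jerrard~\cite{CJ} derived Nambu-Goto dynamics for vortex strings. Their theorem now applies to all $n\neq0$ when $\lambda<1$.

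We have used the name BPS in the sense of~\cite{Atmaja}, and we do not claim that these vortices preserve any supersymmetry. The functions $X_0$ and $X_2$ depend on $n$ and are fixed variationally rather than in closed form. The gain is therefore the sharp bound and its equality case, rather than a simpler way to compute the profiles.

Several questions remain. We have not proved that the minimizing profile is unique for general $G$, $w$, $V$ and $b$. Condition (C3) is sufficient and may not be necessary, although the numerical study of sextic potentials in~\cite{AI} indicates that a locally stable symmetric vortex need not be a global minimum. Finally, the rearrangement step needs $X_2\geq0$. It says nothing about the remaining part of the Jaffe-Taubes conjecture, that no minimum exists for $\lambda>1$ and $|n|\geq2$.

\begin{thebibliography}{99}

\bibitem{Abrikosov} A.~A.~Abrikosov, \emph{On the magnetic properties of superconductors of the second group}, Sov. Phys. JETP {\bf 5} (1957) 1174.

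\bibitem{NO} H.~B.~Nielsen and P.~Olesen, \emph{Vortex-line models for dual strings}, Nucl. Phys. B {\bf 61} (1973) 45.

\bibitem{Bogomolny} E.~B.~Bogomolny, \emph{Stability of classical solutions}, Sov. J. Nucl. Phys. {\bf 24} (1976) 449.

\bibitem{SH} K.~Shiraishi and S.~Hirenzaki, \emph{Bogomol'nyi equations for vortices in Born-Infeld-Higgs systems}, Int. J. Mod. Phys. A {\bf 6} (1991) 2635.

\bibitem{Casana} R.~Casana, E.~da Hora, D.~Rubiera-Garcia and C.~dos Santos, \emph{Topological vortices in generalized Born-Infeld-Higgs electrodynamics}, arXiv:1507.08793.

\bibitem{Shao} K.~Shao, \emph{Vortices and cosmic strings in a generalized Born-Infeld-Higgs model}, arXiv:2208.09807.

\bibitem{MS} E.~F.~Moreno and F.~A.~Schaposnik, \emph{BPS equations and the stress tensor}, arXiv:0811.2359.

\bibitem{ARH} A.~N.~Atmaja, H.~S.~Ramadhan and E.~da Hora, \emph{A detailed study of Bogomol'nyi equations in two-dimensional generalized Maxwell-Higgs model using On-Shell method}, arXiv:1505.01241.

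\bibitem{Atmaja} A.~N.~Atmaja, \emph{Searching for BPS vortices with nonzero stress tensor in generalized Born-Infeld-Higgs model}, arXiv:1807.01483.

\bibitem{Method} A.~N.~Atmaja, \emph{A method for BPS equations of vortices}, arXiv:1511.01620.

\bibitem{BC} M.~S.~Berger and Y.~Y.~Chen, \emph{Symmetric vortices for the Ginzburg-Landau equations of superconductivity and the nonlinear desingularization phenomenon}, J. Funct. Anal. {\bf 82} (1989) 259.

\bibitem{Mu1} K.~Murakami, \emph{Uniqueness of axisymmetric vortices in the magnetic Ginzburg-Landau equations}, arXiv:2611.11360.

\bibitem{GS} S.~Gustafson and I.~M.~Sigal, \emph{The stability of magnetic vortices}, Commun. Math. Phys. {\bf 212} (2000) 257.

\bibitem{JT} A.~Jaffe and C.~Taubes, \emph{Vortices and Monopoles}, Birkh\"auser (1980), Chapter III.

\bibitem{CJ} M.~Czubak and R.~L.~Jerrard, \emph{Topological defects in the abelian Higgs model}, arXiv:1210.2669.

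\bibitem{Riviere} T.~Rivi\`ere, \emph{Towards Jaffe and Taubes conjectures in the strongly repulsive limit}, Manuscripta Math. {\bf 108} (2002) 217.

\bibitem{Mu2} K.~Murakami, \emph{Uniqueness and axial symmetry of degree-one minimizers for the magnetic Ginzburg-Landau energy}, arXiv:2612.37158.

\bibitem{CLP} B.~Carter, D.~Langlois and R.~Prix, \emph{Bogomol'nyi limit for magnetic vortices in rotating superconductor}, arXiv:cond-mat/9910263.

\bibitem{BZ} J.~E.~Brothers and W.~P.~Ziemer, \emph{Minimal rearrangements of Sobolev functions}, J. Reine Angew. Math. {\bf 384} (1988) 153.

\bibitem{BF} A.~Burchard and A.~Ferone, \emph{On the extremals of the P\'olya-Szeg\H{o} inequality}, Indiana Univ. Math. J. {\bf 64} (2015) 1447.

\bibitem{BM} Y.~Brihaye and B.~Mercier, \emph{Classical solutions in the Einstein-Born-Infeld-Abelian-Higgs model}, arXiv:hep-th/0102002.

\bibitem{AI} A.~Alonso-Izquierdo, A.~Gonz\'alez-Parra, K.~Slawinska, A.~Wereszczynski and T.~Winyard, \emph{Type I-II/II-I vortices from dimension-six self-interaction}, arXiv:2610.17437.

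\end{thebibliography}
\end{document}
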